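\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\setlist[enumerate]{label=\rm{(\arabic*)}, ref=(\arabic*)}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\tr}{tr}
\newcommand{\MM}{\mathcal{M}}
\newcommand{\MB}{\mathcal{B}}
\newcommand{\MC}{\mathcal{C}}
\newcommand{\ME}{\mathcal{E}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}

\title{On the simplicity of lattices defined by bireversible automata}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that no algorithm can decide whether a torsion-free cocompact lattice in a product of two trees is a simple group.
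\end{abstract}

\maketitle

\section{Introduction}

A bireversible Mealy automaton generates a group, and so does its dual.
Glasner and Mozes \cite{GM05} observed that the interplay between the two is recorded by a \emph{complete square complex}, that is, a square complex covered by a product of two trees.
The fundamental groups of finite complete square complexes are among the most tractable groups from the algorithmic point of view: they are CAT(0) and biautomatic \cite{NR98}.
Nevertheless, they may fail to be residually finite \cite{Wise07}, and Burger and Mozes showed that they may even be simple \cite{BM00b}.

Francoeur and Mitrofanov \cite{FM21} used the orbits of the dual action to find free subsemigroups in reversible automata semigroups, and asked whether these orbits can be described effectively.
In this paper, we use dual orbits to control the normal subgroups of the associated lattice.
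Our main result is the following.

\begin{thm}\label{thm:Main}
There is no algorithm that, given a finite complete square complex, decides whether its fundamental group is simple.
The same holds for the properties of being virtually simple and of being just infinite.
\end{thm}

The simple lattices of Burger and Mozes, and later those of Rattaggi \cite{Rat07} and Radu \cite{Radu20}, were recognised by combining a normal subgroup theorem with finite computations.
The proof of Theorem \ref{thm:Main} shows that no criterion of this kind can recognise all simple lattices.

\begin{cor}\label{cor:NotRE}
The finite complete square complexes with simple fundamental group do not form a recursively enumerable set.
\end{cor}

For arbitrary finite presentations, simplicity is undecidable by the Adian--Rabin theorem \cite{LS77}.
The groups used there have unsolvable word problem, so that argument says nothing about CAT(0) or biautomatic groups.
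To our knowledge, Theorem \ref{thm:Main} is new for both classes.
The closest earlier results that we know are due to Bridson and Wilton \cite{BW15}, who showed that one cannot decide whether the fundamental group of a non-positively curved square complex has a non-trivial finite quotient, and to D'Angeli, Rodaro and W\"achter \cite{DRW24}, who showed that one cannot decide whether an automaton semigroup is free.

\subsection*{Organisation of the paper}
In Section \ref{sec:Prelim}, we attach a lattice to a bireversible automaton and state a more precise version of Theorem \ref{thm:Main}.

In Section \ref{sec:Paths}, we give local conditions under which the stabiliser of an arbitrarily long path in a tree still moves the next edge.
This is a variant of an argument of Burger and Mozes \cite[Proposition 3.3.1]{BM00a}, carried out with subnormal subgroups in the manner of Wielandt.

In Section \ref{sec:Relations}, we build automata for which these conditions hold, unless a given word is trivial in a given finitely presented group, in which case a relation appears.
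Undecidability enters through Mihailova's construction, in the form used in \cite{BMV10,SV12}, and through automata given by rational series, as in \cite{SS20}.

In Section \ref{sec:Simple}, we enlarge these automata so that the lattice becomes virtually simple when there is no relation.
Enlarging a square complex to make its group simple is an idea of \cite{BM00b}.
The difficulty here is to do it without destroying a relation that may exist and that we cannot find.
We discuss some remaining questions in Section \ref{sec:Outlook}.

\section{Preliminaries}\label{sec:Prelim}

\subsection{Mealy automata}
A \emph{Mealy automaton} is a triple $\MM=(Q,A,\tau)$, where $Q$ and $A$ are finite sets of \emph{states} and \emph{letters} and $\tau\colon Q\times A\to A\times Q$ is a map.
As in \cite{FM21}, we write $\tau(q,a)=(q\cdot a,q@a)$.
We call the pair $(q,a)$ a \emph{tile}, and picture it as a square with opposite sides $q$, $q@a$ and opposite sides $a$, $q\cdot a$.
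The automaton is \emph{bireversible} if $\tau$ and all the maps $a\mapsto q\cdot a$ and $q\mapsto q@a$ are bijections.
Equivalently, any choice of two adjacent sides determines exactly one tile.
All our automata will be bireversible.

We set $q^{-1}\cdot(q\cdot a)=a$ and $q^{-1}@(q\cdot a)=(q@a)^{-1}$.
When $q$ reads $a$, or when $q^{-1}$ reads $q\cdot a$, we say that it \emph{uses} the tile $(q,a)$.
The two operations extend to words $w,w'$ over $Q^{\pm1}$ and $x,x'$ over $A$ by
\begin{align*}
ww'\cdot x&=w\cdot(w'\cdot x), & ww'@x&=(w@(w'\cdot x))(w'@x),\\
w@xx'&=(w@x)@x', & w\cdot xx'&=(w\cdot x)((w@x)\cdot x').
\end{align*}
Each map $@a$ permutes the reduced words of a given length, and we denote its inverse by $@a^{-1}$.
The words $w@x$ with $x\in A^*$ are the \emph{sections} of $w$.
They form an orbit of the group generated by the maps $@a$.
The orbits of this group on $Q$ are the \emph{components} of $\MM$.

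A word $w$ is a \emph{relation} if it acts trivially on $A^*$, that is, if all its sections fix all letters.
A letter $\nu$ is \emph{neutral} if $\tau(q,\nu)=(\nu,q)$ for all $q\in Q$.

\subsection{Lattices associated with automata}
\begin{defn}
Let $\Theta$ be a finite tree with oriented edges.
An \emph{automaton over $\Theta$} is a bireversible automaton $\MM$ together with a bijection between its components and the edges of $\Theta$.
We require the alphabet and each component to have at least two elements.
\end{defn}

Let $\Sigma_\MM$ be the graph obtained from $\Theta$ by replacing each edge with parallel edges, one for each state of the corresponding component.
Paths are assumed not to backtrack.
A path that crosses $s_1,\dots,s_n\in Q^{\pm1}$ in this order has \emph{label} $s_n\cdots s_1$, and we identify a path in $\Sigma_\MM$ with its label.

\begin{defn}
An automaton $\MM$ over $\Theta$ is \emph{faithful} if no non-empty path in $\Sigma_\MM$ is a relation.
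It is \emph{degenerate} if some non-empty closed path is a relation.
\end{defn}

We define a square complex $X_\MM$ as follows.
Take two copies of $\Sigma_\MM$, called levels $0$ and $1$.
For each vertex of $\Theta$, join its copy in level $0$ to its copy in level $1$ by one edge for each letter.
For each tile $(q,a)$, glue a square whose sides are $q$ in level $0$, $q@a$ in level $1$, $a$ at the origin of $q$ and $q\cdot a$ at the terminus of $q$.

By bireversibility, every vertex link is a complete bipartite graph.
Hence the universal cover of $X_\MM$ is a product $T\times T'$ of trees \cite{Wise07}, where $T$ covers $\Sigma_\MM$ and $T'$ covers the graph with two vertices and edge set $A$.
These trees are locally finite and have no leaves.
The group $\Gamma_\MM=\pi_1(X_\MM)$ is a torsion-free cocompact lattice in $\Aut(T)\times\Aut(T')$.

Fix a vertex $(o,o')$ of $T\times T'$ in level $0$.
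We label $T$ and $T'$ through the fibres $T\times\{o'\}$ and $\{o\}\times T'$.

\begin{lemma}\label{lemma:Action}
Let $\MM$ be an automaton over $\Theta$.
\begin{enumerate}
\item For a vertex $v$ of $T$ and letters $a,b$, there is an element $\langle a,b\rangle_v\in\Gamma_\MM$ that fixes $v$ and sends the path from $v$ labelled $w$ to the path from $v$ labelled $(w@a)@b^{-1}$. These elements generate the stabiliser of $v$.
\item The stabiliser of $o'$ is $\pi_1(\Sigma_\MM)$. A closed path that is a relation acts trivially on $T'$. The converse holds if $\MM$ has a neutral letter.
\end{enumerate}
\end{lemma}

\begin{proof}
From $(v,o')$, follow the edge $a$ and then the edge $b$ backwards, arriving at $(v,o'')$.
A path of $T$ starting at $v$ and labelled $w$ in the fibre over $o'$ is labelled $(w@a)@b^{-1}$ in the fibre over $o''$.
Let $\langle a,b\rangle_v$ be the deck transformation sending $(v,o'')$ to $(v,o')$.
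The loops formed by two letters generate the fundamental group of $X_\MM$'s fibre over the image of $v$ in $\Theta$, and this group is the stabiliser of $v$.
This proves (1).

Symmetrically, a closed path $w$ acts on paths of $T'$ by filling in rectangles with tiles.
If all its sections fix all letters, then opposite sides of these rectangles have the same letters.
If $\nu$ is neutral, then the action of $w$ on the paths $a_1\nu^{-1}a_2\nu^{-1}\cdots$ reproduces its action on $A^*$.
This proves (2).
\end{proof}

Recall that an infinite group is \emph{just infinite} if its non-trivial normal subgroups have finite index.
We will deduce Theorem \ref{thm:Main} from the following statement.

\begin{thm}\label{thm:Precise}
Let $H$ be a finitely presented group.
There is an algorithm that, given a word $h$ in the generators of $H$, constructs a finite complete square complex whose fundamental group $\Gamma_h$ has the following properties.
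\begin{enumerate}
\item If $h\neq1$ in $H$, then $\Gamma_h$ is just infinite and virtually simple.
\item If $h=1$ in $H$, then $\Gamma_h$ has an infinite normal subgroup of infinite index.
\end{enumerate}
\end{thm}

We will use the normal subgroup theorem of Bader and Shalom in the following form.

\begin{thm}[{\cite[Theorem 1.1]{BS06}}]\label{thm:NST}
Let $G$ and $G'$ be non-discrete, compactly generated, totally disconnected locally compact groups in which every non-trivial closed normal subgroup is cocompact.
Then every cocompact lattice in $G\times G'$ with dense projections to both factors is just infinite.
\end{thm}

\subsection{Alternating groups}
Let $Y$ be a finite set with $|Y|\geq5$.
We say that a group $L$ is \emph{full} on $Y$ if it acts on $Y$ and its image contains $\Alt(Y)$.
We will use three standard facts.
\begin{itemize}
\item If $L$ is full on $Y$ and $L'\trianglelefteq L$, then $L'$ is either trivial or full on $Y$. It is full if $\Alt(Y)$ is not a subquotient of $L/L'$.
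\item A subdirect product of finitely many non-abelian simple groups is a direct product of non-abelian simple groups.
\item If $K$ is subnormal in $L$, then $[L,K,\dots,K]\leq K$ when $K$ is repeated enough times.
\end{itemize}

\section{Stabilisers of paths}\label{sec:Paths}

Let $\Gamma$ act on a locally finite tree $T$, and let $m\geq6$.
In this section edges are oriented, and $\bar e$ is the reverse of $e$.

\begin{defn}
A \emph{system of ports} is a non-empty $\Gamma$-invariant family of pairwise disjoint sets, called \emph{ports}, each made of $m$ edges with a common origin.
An edge $e$ is \emph{thick} if it lies in a port, which we then denote by $B(e)$, and \emph{thin} otherwise.
We require that the reverse of a thick edge be thick, and that each vertex be the origin of at most $m-2$ ports and at most $m-2$ thin edges.
\end{defn}

A thick edge $f$ \emph{follows} a thick edge $e$ if some path of length at least two begins with $e$, ends with $f$, and has no other thick edges.
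Consider the following conditions.
\begin{enumerate}[label=(P\arabic*), ref=(P\arabic*)]
\item\label{P1} The stabiliser of each port is full on it.
\item\label{P2} If $f$ follows $e$ and $B(f)\neq B(\bar e)$, then the stabiliser of both $e$ and $B(f)$ is full on $B(f)$.
\item\label{P3} If $e\neq e'$ lie in the same port, $f$ follows $e$ and $f'$ follows $e'$, then some element of $\Gamma$ fixes $B(e)$ and $B(f')$ pointwise and permutes $B(f)$ non-trivially.
\end{enumerate}

\begin{lemma}\label{lemma:Paths}
Assume \ref{P1}, \ref{P2} and \ref{P3}, and let $e_1,\dots,e_n$ be a path with $e_n$ thick.
Then some subgroup of $\Gamma$ fixes the origins of $e_1,\dots,e_n$, fixes pointwise every port other than $B(e_n)$ that contains $e_i$ or $\bar e_i$ for some $i<n$, and is full on $B(e_n)\setminus\{\bar e_{n-1}\}$.
\end{lemma}

\begin{proof}
Call an element \emph{quiet} at a vertex if it fixes that vertex, fixes the thin edges leaving it and stabilises the ports leaving it.
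For $e_j$ thick, put $X_j=B(e_j)\setminus\{\bar e_{j-1}\}$, where nothing is removed if $j=1$.
Let $L_j$ be the stabiliser of both $B(e_j)$ and $X_j$.
Let $K_j$ be the group of elements that are quiet at the origins of $e_1,\dots,e_j$ and fix pointwise every port other than $B(e_j)$ containing $e_i$ or $\bar e_i$ for some $i<j$.

The group $K_j$ is subnormal in $L_j$.
Indeed, impose its defining conditions one at a time, walking back along the path from the origin of $e_j$.
Each condition defines the kernel of an action of the group obtained so far, and after the conditions at one vertex have been imposed, the previous vertex is fixed.

We prove by induction that $K_j$ is full on $X_j$.
If $e_j$ is the first thick edge, the successive quotients in this chain embed in $\Sym(m-2)\times\Sym(m-2)$, so the claim follows from \ref{P1}.
Now suppose that it holds for $e=e_j$, and let $f=e_k$ be the next thick edge.
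Put $Y=X_k$, so that $|Y|=m-1$ if $B(f)=B(\bar e)$ and $|Y|=m$ otherwise.

Let $N_1$ be the pointwise stabiliser of $B(e)$.
Let $N$ consist of the elements of $N_1$ that
\begin{itemize}
\item are quiet at every vertex reached from the terminus of an edge of $B(e)$ by at most $k-j-1$ thin edges;
\item fix $B(\bar x)$ pointwise for every $x\in B(e)$, in the case where $B(f)\neq B(\bar e)$.
\end{itemize}
Then $N$ is normal in $L_j$ and $K_j\cap N\leq K_k$.

We first check that $N$ is full on $Y$.
The stabiliser of $e$ and $B(f)$ is full on $Y$, by \ref{P1} if $B(f)=B(\bar e)$ and by \ref{P2} otherwise.
Its intersection with $N_1$ is a normal subgroup, which is non-trivial on $Y$ by \ref{P3} and hence full.
The group $N_1/N$ is an iterated extension of subgroups of $\Sym(|Y|-1)$, so $\Alt(Y)$ is not a subquotient of it.
Thus $N$ is full on $Y$.

Let $\mathcal Y$ be the orbit of the set $Y$ under $L_j$.
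Each member of $\mathcal Y$ lies beyond exactly one edge of $X_j$, and $N$ is full on it.
Let $N^+$ be the subgroup of $N$ inducing even permutations on all members of $\mathcal Y$, and let $\Pi$ be its image in $\prod_{Y'\in\mathcal Y}\Alt(Y')$.
This is a subdirect product, so $\Pi$ is a direct product of non-abelian simple groups, which $L_j$ permutes by conjugation.
For each $Y'\in\mathcal Y$, exactly one of these factors acts non-trivially on $Y'$, and it maps isomorphically onto $\Alt(Y')$.

Suppose that a factor $S$ acts non-trivially on two sets $Y',Y''$ lying beyond different edges of $X_j$.
By \ref{P3}, some $r\in N_1\leq L_j$ is trivial on $Y''$ and permutes $Y'$ non-trivially.
Since $r$ stabilises $Y''$, it normalises $S$, and since $S$ is faithful on $Y''$, it centralises $S$.
Then $r$ commutes with $\Alt(Y')$ on $Y'$, which is impossible.

Each factor is therefore supported beyond a single edge of $X_j$.
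As $K_j$ is transitive on $X_j$, it normalises no factor.
The normal subgroup $[\Pi,K_j]$ of $\Pi$ thus has non-trivial projection to every factor, so it equals $\Pi$.
Consequently, every iterated commutator subgroup $[N^+,K_j,\dots,K_j]$ maps onto $\Pi$.
These subgroups lie in $N$, and by subnormality they eventually lie in $K_j$.
Hence $K_j\cap N$ is full on $Y$, and so is $K_k$.
\end{proof}

\begin{cor}\label{cor:Normal}
Assume moreover that $T$ has no leaves and that $\Gamma$ acts cocompactly.
Let $G$ be the closure of the image of $\Gamma$ in $\Aut(T)$.
Then $G$ is not discrete, and for every non-trivial normal subgroup $N$ of $G$ and every port $B$, the stabiliser of $B$ in $N$ is full on $B$.
\end{cor}

\begin{proof}
There is a ray made of thick edges, and by Lemma \ref{lemma:Paths} the stabilisers of its initial segments strictly decrease.
Thus $G$ is not discrete.

If $N$ stabilised $B$, it would fix the $G$-orbit of a vertex, and hence the convex hull of this orbit, which is $T$.
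So there is $n\in N$ with $n^{-1}B\neq B$.
Choose a path beginning with the reverse of an edge of $n^{-1}B$ and ending with an edge of $B$.
Lemma \ref{lemma:Paths} gives $x\in G$ that fixes $n^{-1}B$ pointwise and permutes $B$ non-trivially.
Then $nxn^{-1}x^{-1}\in N$ permutes $B$ non-trivially, and we conclude by \ref{P1}.
\end{proof}

\section{Relations in bireversible automata}\label{sec:Relations}

Fix a finitely presented group $H=\langle x_1,\dots,x_k\mid R\rangle$ with $k\geq1$.
The aim of this section is the following result.

\begin{prop}\label{prop:Dichotomy}
Given a word $h$ in the generators of $H$, one can compute an automaton $\MM_h$ over a tree with two edges that is faithful if $h\neq1$ in $H$ and degenerate if $h=1$ in $H$.
\end{prop}

\subsection{Multiplying the states}
Let $\MM=(Q,A,\tau)$ be an automaton over $\Theta$ with a neutral letter $\nu$.
Let $Q_0$ be one of its components, and let $\sim$ be a reflexive and symmetric relation on the set $Q_0\times A$ of tiles.
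Put $m=|Q|+5$ and $[m]=\{1,\dots,m\}$.

An \emph{instruction} assigns to each tile $c\in Q_0\times A$ a subset $J_c\subseteq[m]$ and two permutations $\pi_{c,0},\pi_{c,1}$ of $[m]$ that preserve $J_c$.
A tile $c$ is \emph{active} if $J_c$ is non-empty or one of its two permutations is non-trivial.
We require any two active tiles to be related by $\sim$.
We denote by $\iota_0$ the instruction with no active tile.

The automaton $\MM^\sim$ has state set $(Q\setminus Q_0)\sqcup(Q_0\times[m])$.
Its letters are the triples $(a,\iota,z)$, where $a\in A$, $\iota$ is an instruction and $z\in\ZZ/2\ZZ$ is called the \emph{bit}.
A state outside $Q_0$ reads the coordinate $a$ as it does in $\MM$ and leaves $\iota$ and $z$ unchanged.
For $c=(q,a)\in Q_0\times A$, we set
\[
(q,i)\cdot(a,\iota,z)=(q\cdot a,\ \iota,\ z+1_{J_c}(i)),\qquad
(q,i)@(a,\iota,z)=(q@a,\ \pi_{c,z}(i)).
\]

This automaton is bireversible.
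Indeed, two adjacent sides of a tile determine $c$ and $\iota$.
Either of the indices $i$ and $\pi_{c,z}(i)$ tells us whether the bit changes, so both bits are known, and then so are both indices.
The letter $(\nu,\iota_0,0)$ is neutral and $Q_0\times[m]$ is a component, so $\MM^\sim$ is again an automaton over $\Theta$.
Forgetting indices, instructions and bits maps tiles of $\MM^\sim$ to tiles of $\MM$; we call this the \emph{projection} to $\MM$.

\begin{defn}
A \emph{bridge} is a path in $\Sigma_\MM$ of length at least two whose first and last edges, and no others, lie in $Q_0^{\pm1}$.
The relation $\sim$ is \emph{linking} if every bridge has a section in which, on reading some letter, the first and last edges use two distinct tiles related by $\sim$.
\end{defn}

\begin{lemma}\label{lemma:Faithful}
Suppose that $\sim$ is linking and that no non-empty path of $\Sigma_\MM$ avoiding $Q_0^{\pm1}$ is a relation.
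Then $\MM^\sim$ is faithful.
\end{lemma}

\begin{proof}
Let $T$ be the tree covering $\Sigma_{\MM^\sim}$.
At each vertex, group into one port the edges whose labels differ only by their index.
This is a system of ports for $\Gamma_{\MM^\sim}$, whose thin edges are those labelled by $(Q\setminus Q_0)^{\pm1}$.

For a vertex $v$, a letter $a\in A$ and an instruction $\iota$, put
\[r(a,\iota)=\langle(a,\iota,0),(a,\iota_0,0)\rangle_v.\]
This element preserves the projection of the label of each path from $v$, and changes the indices as they change on reading $(a,\iota,0)$.
All edges of a given port use the same tile of $\MM$ in this process.
Below, all data of $\iota$ that are not mentioned are trivial.

For \ref{P1}, let $c$ be the tile used by a port at $v$ and take $\pi_{c,0}=\pi_{c,1}$ arbitrary.

Now let $f$ follow $e$, let $v$ be the origin of $e$ and let $i$ be the index of $e$.
Suppose first that $B(f)\neq B(\bar e)$.
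Then the path from $e$ to $f$ projects to a bridge.
Conditions \ref{P2} and \ref{P3} are invariant under the group, and the elements $\langle(a,\iota_0,0),(\nu,\iota_0,0)\rangle_v$ allow us to replace this bridge by any of its sections.
We may thus assume that, on reading some $a\in A$, its first and last edges use distinct tiles $c\sim c'$.
Take $J_c=\{i\}$, and let $\pi_{c',1}$ be any permutation.
Then $r(a,\iota)$ fixes $B(e)$ pointwise.
The bit equals $1$ after $e$ and $0$ after every other edge $e'$ of $B(e)$, and thin edges do not change it.
Hence $r(a,\iota)$ acts on $B(f)$ by $\pi_{c',1}$, and fixes $B(f')$ pointwise whenever $f'$ follows such an $e'$.
This gives \ref{P2} and \ref{P3} for the pair $e,f$.

Suppose next that $B(f)=B(\bar e)$.
On reading any $a\in A$, the ports $B(e)$ and $B(\bar e)$ use the same tile $c$.
Take $J_c=\{i\}$, and let $\pi_{c,1}$ be a non-trivial permutation fixing $i$.
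An index is then changed only if it differs from $i$ and its edge uses $c$ and receives the bit $1$.
As before, $r(a,\iota)$ is the element required by \ref{P3}.

Finally, suppose that a non-empty path $w$ is a relation of $\MM^\sim$.
Its projection is a relation of $\MM$, so $w$ has a thick edge.
Write $w=w_2sw_1$, where $s=(q,i)^{\pm1}$ is the last thick edge.
By Lemmas \ref{lemma:Paths} and \ref{lemma:Action}, $w$ has a section $w_2's'w_1$, where $s'=(q,i')^{\pm1}$ has the same sign as $s$, $i'\neq i$, and $w_2'$ is thin.
This section is a relation too, so $w_2s$ and $w_2's'$ act in the same way.
Let $c$ be the tile used by $q^{\pm1}$ on reading some $a\in A$, and take $J_c=\{i\}$.
Then $w_2s$ changes the bit of $(a,\iota,0)$ and $w_2's'$ does not, a contradiction.
\end{proof}

\subsection{An orbit problem}
Let $U=M_2(\FF_2)\oplus M_2(\FF_2)\cong\FF_2^8$, and put $\lambda_1(Z,Z')=\tr Z$ and $\lambda_2(Z,Z')=\tr Z'$.
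A word $g$ in the states of an automaton with alphabet $U$ and their inverses is \emph{matching} if
\[\lambda_1(g'\cdot x)=\lambda_2(x)\quad\text{for every section $g'$ of $g$ and every $x\in U$}.\]
Identify infinite sequences over $U$ with elements of $\FF_2[[t]]^8$.
Then $g$ is matching if and only if $\lambda_1\circ g=\lambda_2$ on $\FF_2[[t]]^8$.

\begin{lemma}\label{lemma:Orbit}
Given $h$, one can compute a bireversible automaton $\ME$ with alphabet $U$ and states $s_0,\dots,s_{n-1}$, where $n\geq3$ and $s_0$ acts trivially, such that $\ME$ has a matching word if and only if $h=1$ in $H$.
\end{lemma}

\begin{proof}
Let $\phi=t/(1+t)$, and consider the polynomial ring $\FF_2[\phi]\subset\FF_2[[t]]$.
For $i\neq j$, take the automaton with state set $\FF_2$ and
\[\tau(c,x)=(x+c\,\mathbf{e}_i,\ c+x_j),\]
where $\mathbf{e}_i$ is the $i$-th basis vector of $U$ and $x_j$ is the $j$-th coordinate of $x$.
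It is bireversible.
Its state $0$ acts as the elementary matrix $E_{ij}(\phi)$, and its state $1$ acts as an affine map with the same linear part.
The matrix $E_{ij}(1)$ is realised by an automaton with one state.
These involutions generate $\SL_8(\FF_2[\phi])$.
By composing automata, we can therefore compute, for each matrix $M$ in this group, a bireversible automaton all of whose states act as affine maps with linear part $M$, and one of whose states acts as $M$.

The group $\SL_2(\FF_2[\phi])$ contains a non-abelian free group, by Nagao's theorem \cite[II.1.6]{Serre80}.
Fix an embedding in it of the free group $F$ on $x_1,\dots,x_k$.
Let $L\leq\SL_8(\FF_2[\phi])$ be generated by the maps sending $(Z,Z')$ to
\[(x_iZx_i^{-1},Z')\ \ (1\leq i\leq k),\qquad (rZ,Z')\ \ (r\in R),\qquad (hZ',h^{-1}Z).\]
Let $\ME$ be the disjoint union of the automata attached to these generators and of a trivial state $s_0$.
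Every word in its states acts as an affine map with linear part in $L$, and every element of $L$ is realised by a word.
So a matching word exists if and only if $\lambda_2\in\lambda_1\circ L$.

For $y\in F$, the linear forms $\lambda_{1,y}=\tr(yZ)$ and $\lambda_{2,y}=\tr(yZ')$ are pairwise distinct.
Composition with the first two kinds of generators fixes $\lambda_{2,y}$ and sends $\lambda_{1,y}$ to $\lambda_{1,x_i^{-1}yx_i}$ and $\lambda_{1,yr}$, respectively.
The last generator exchanges $\lambda_{1,y}$ and $\lambda_{2,yh}$.
Hence $\lambda_1\circ L$ consists of the forms $\lambda_{1,y}$ and $\lambda_{2,yh}$ with $y$ in the normal closure of $R$.
It contains $\lambda_2$ if and only if $h=1$ in $H$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Dichotomy}}
We first gather the states of $\ME$ into one component.
Consider the automaton whose states are the $n$-tuples of states of $\ME$ and whose alphabet is $U\sqcup\{\gamma,\nu\}$.
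A tuple reads a letter of $U$ with its first entry, as in $\ME$, leaving the other entries unchanged.
On reading $\gamma$, it outputs $\gamma$ and is rotated by one step.
The letter $\nu$ is neutral.
This automaton is bireversible.
Let $\MB$ be its component containing $(s_0,\dots,s_{n-1})$, viewed as an automaton over a single edge $o\to o_1$.

Let $\MB_1=\MB^\sim$, where all tiles are related.
A bridge of $\MB$ consists of two distinct states with opposite signs, and these always use distinct tiles.
By Lemma \ref{lemma:Faithful}, $\MB_1$ is faithful.
Let $A_1$ be its alphabet.
For $a\in A_1$, write $\hat a\in U\sqcup\{\gamma,\nu\}$ for its projection.
For a word $g$ in the states of $\MB_1$ and their inverses, write $\hat g$ for the word of $\ME$ formed by the first entries of its projection.
We record three consequences of the definitions.
\begin{enumerate}[label=(\alph*), ref=(\alph*)]
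\item\label{a} If $\hat a\in U$, then $\widehat{g\cdot a}=\hat g\cdot\hat a$ and $\widehat{g@a}=\hat g@\hat a$. Otherwise, $\widehat{g\cdot a}=\hat a$.
\item\label{b} If the number of letters of $y\in A_1^*$ projecting to $\gamma$ is divisible by $n$, then $\widehat{g@y}$ is a section of $\hat g$.
\item\label{c} Every element of the group generated by $\ME$ is represented by $\hat g$ for some closed path $g$ at $o$. Indeed, $s_j$ acts as $s_0^{-1}s_j$, and each $s_j$ is the first entry of a state of $\MB$.
\end{enumerate}

Next, we add to $\MB_1$ a component $Q_0=\ZZ/n\ZZ$ over a new edge $o\to o_2$.
A state $\rho\in Q_0$ outputs the letter $a$ that it reads.
It moves to $\rho+1$ if $\hat a=\gamma$, and stays at $\rho$ otherwise.
Call the resulting automaton $\MC$.

We define a symmetric relation on $Q_0\times A_1$.
Tiles $(\rho,a)$ and $(\rho',a')$ with $\rho'-\rho\neq\pm1$ are always related.
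In the remaining case,
\[
(\rho,a)\sim(\rho+1,a')\iff \rho=0,\quad \hat a,\hat a'\in U\quad\text{and}\quad\lambda_1(\hat a')\neq\lambda_2(\hat a).
\]
This is unambiguous because $n\geq3$.
We set $\MM_h=\MC^\sim$.

\subsubsection*{The case $h\neq1$}
By Lemma \ref{lemma:Faithful}, it suffices to show that $\sim$ is linking.
A bridge of $\MC$ has the form $\rho'^{-1}\rho$ or $\rho'g\rho^{-1}$, where $g$ is a possibly empty closed path of $\MB_1$ at $o$.
In the first case we let $g$ be empty.
On reading $a$, the first and last edges use the tiles $(\rho,a)$ and $(\rho',g\cdot a)$.
Passing to a section preserves $\rho'-\rho$.

If $\rho'=\rho$, these tiles are always related.
The path $g$ is then non-empty, so one of its sections moves a letter, and for this section and letter the tiles are distinct.
If $\rho'-\rho\notin\{0,\pm1\}$, the tiles are always distinct and related.
In the remaining case, after reversing the bridge if necessary and passing to a section, we may assume that $\rho=0$ and $\rho'=1$.
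By Lemma \ref{lemma:Orbit}, $\hat g$ is not matching.
By \ref{a}, we may pass to a further section, still with $\rho=0$, for which $\lambda_1(\hat g\cdot\hat a)\neq\lambda_2(\hat a)$ for some $a$ with $\hat a\in U$.
The two tiles are then distinct and related.

\subsubsection*{The case $h=1$}
By Lemma \ref{lemma:Orbit} and \ref{c}, there is a closed path $g$ of $\MB_1$ at $o$ with $\hat g$ matching.
Using the states $(\rho,i)\in Q_0\times[m]$ of $\MM_h$, put
\[u=(0,2)^{-1}(0,1),\qquad u'=(1,2)^{-1}(1,1),\qquad v=g^{-1}u'g.\]
The closed paths $u$ and $v$ are non-trivial and involve disjoint sets of states.
Their commutator therefore reduces to a non-empty closed path.
We show that $u$ and $v$ act as commuting maps.

Consider an input word with letters $(a_j,\iota_j,z_j)$.
Neither $u$ nor $v$ changes the $a_j$ or the $\iota_j$, so we regard these as fixed and consider the action on the bits.
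Let $(a_j')$ be the image of $(a_j)$ under $g$, and let $\rho_j$ be the number of $l<j$ with $\hat a_l=\gamma$, taken modulo $n$.
At position $j$, both edges of $u$ use the tile $c_j=(\rho_j,a_j)$ of $\MC$, and both edges of $u'$ use $c_j'=(\rho_j+1,a_j')$.
These tiles do not depend on the bits.

If $\rho_j=0$ and $\hat a_j\in U$, then $\lambda_1(\hat a'_j)=\lambda_2(\hat a_j)$ by \ref{a} and \ref{b}.
So $c_j\not\sim c_j'$ for every $j$, and these two tiles are never both active for $\iota_j$.
The sets $I=\{j: c_j\text{ is active}\}$ and $I'=\{j: c_j'\text{ is active}\}$ are thus disjoint.
An inactive tile changes neither the bit nor the index.
Hence $u$ changes only the bits in $I$, as a function of the bits in $I$, and $v$ does the same with $I'$.
It follows that $u$ and $v$ commute, so $\MM_h$ is degenerate. \qed

\section{Simple lattices}\label{sec:Simple}

It remains to turn the dichotomy of Proposition \ref{prop:Dichotomy} into a statement about normal subgroups.

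\begin{prop}\label{prop:Enlarge}
Given an automaton $\MM$ over a tree $\Theta$ with at least one edge, one can compute an automaton $\MM^+$ over a larger tree with the following properties.
\begin{enumerate}
\item If $\MM$ is faithful, then $\Gamma_{\MM^+}$ is just infinite and virtually simple.
\item If $\MM$ is degenerate, then $\Gamma_{\MM^+}$ has an infinite normal subgroup of infinite index.
\end{enumerate}
\end{prop}

\subsection{Adding states and letters}
Let $\MM=(Q,A,\tau)$, and put $A'=A\sqcup\{\nu_0,\nu_1,\ell_1,\ell_2\}$.
We declare the four new letters to be neutral for the states in $Q$.
Let
\[P=\{t_b : b\in A'\setminus\{\nu_0\}\}\sqcup P_0,\qquad |P_0|=|Q|+|A|,\qquad m=|P|,\]
and fix distinct elements $p_0,p_1\in P_0$.
We choose permutations $\sigma_p\in\Sym(A')$ and $\pi_b\in\Sym(P)$ as follows:
\begin{itemize}
\item $\sigma_{t_b}$ is the transposition $(\nu_0\ b)$, and $\sigma_p=1$ for $p\in P_0$;
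\item the $\pi_a$ with $a\in A$ are pairwise distinct and supported in $P_0$;
\item $\pi_{\nu_0}=\pi_{\nu_1}=1$, $\pi_{\ell_1}$ is an $(m-1)$-cycle fixing $t_{\ell_1}$, and $\pi_{\ell_2}=(t_{\ell_1}\ p_1)$.
\end{itemize}
The $\sigma_p$ generate $\Sym(A')$, and $\pi_{\ell_1},\pi_{\ell_2}$ generate $\Sym(P)$.

For each pair $(p,b)$, we have $\sigma_p(b)=b$ or $\pi_b(p)=p$.
It follows that
\[\tau(p,b)=(\sigma_p(b),\pi_b(p))\]
defines a bireversible automaton $\mathcal P$ with one component.
It also follows that the inverse states obey the same rule, and that exchanging the two levels amounts to replacing each $\pi_b$ by its inverse.

Let $\Theta^+$ be obtained by attaching a new leaf to every vertex of $\Theta$.
Let $\MM^+$ be the automaton over $\Theta^+$ with alphabet $A'$ that has the components of $\MM$ over the edges of $\Theta$ and a copy of $\mathcal P$ over each new edge.
Write $\Gamma=\Gamma_{\MM^+}$, let $T\times T'$ be the universal cover of $X_{\MM^+}$, and choose the base vertex $o$ over a vertex of $\Theta$.

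A relation of $\MM$ is still a relation of $\MM^+$, since the new letters are neutral for $Q$.
If $\MM$ is degenerate, then by Lemma \ref{lemma:Action} the kernel of the action of $\Gamma$ on $T'$ is non-trivial.
It is infinite because $\Gamma$ is torsion-free, and it has infinite index because $\Gamma$ acts cocompactly on $T'$.
This proves part (2) of Proposition \ref{prop:Enlarge}.

From now on, we assume that $\MM$ is faithful.
Let $G$ and $G'$ be the closures of the images of $\Gamma$ in $\Aut(T)$ and $\Aut(T')$.

\subsection{The two projections}
\begin{lemma}\label{lemma:FirstFactor}
The group $G$ is not discrete, and its non-trivial closed normal subgroups are cocompact.
\end{lemma}

\begin{proof}
At each vertex of $T$, the edges coming from $\mathcal P$ form one port, which we identify with $P$.
The thin edges are those labelled by $Q^{\pm1}$.

After crossing at most one thick edge and any number of thin edges, the letter $\nu_1$ has become $\nu_0$ or $\nu_1$, and neither of these changes any state.
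So $@\nu_1$ fixes every path that does not continue past its second thick edge, and $\langle b,\nu_1\rangle_v$ acts on such paths as $@b$.
We will only consider such paths, and we abbreviate $\langle b,\nu_1\rangle_v$ to $\langle b\rangle_v$.

The elements $\langle\ell_1\rangle_v$ and $\langle\ell_2\rangle_v$ induce $\Sym(P)$ on the port at $v$, which gives \ref{P1}.

In \ref{P3}, we may therefore assume that $e$ and $e'$ correspond to $t_{\ell_1}$ and $p_0$.
Let $v$ be their origin.
The element $\langle\nu_0\rangle_v$ fixes $B(e)$ pointwise.
The letter $\nu_0$ becomes $\ell_1$ after $e$ and remains $\nu_0$ after $e'$.
Both letters are neutral for thin edges.
So $\langle\nu_0\rangle_v$ acts on $B(f)$ by $\pi_{\ell_1}$ and fixes $B(f')$ pointwise, as required.

For \ref{P2}, let $v$ be the terminus of $e$ and $v'$ the origin of $f$.
They are joined by a non-empty thin path, whose label $g$ is not a relation of $\MM$.
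After applying an element fixing $v$, we may assume that $g\cdot a=a'\neq a$ for some $a\in A$.
Let $D\leq\Sym(P)\times\Sym(P)$ be the group induced on the ports at $v$ and $v'$ by the stabiliser of these two vertices.

The group generated by $\langle\ell_1\rangle_v$ and $\langle\ell_2\rangle_v$ fixes all thin paths from $v$, and it induces the diagonal subgroup $\{(\pi,\pi)\}$.
Its conjugate by $\langle a\rangle_v$ also fixes all thin paths from $v$, and it induces the pairs $(\pi_a^{-1}\pi\pi_a,\ \pi_{a'}^{-1}\pi\pi_{a'})$.
Since $\pi_a\neq\pi_{a'}$ and $\Sym(P)$ has trivial centre, $D$ strictly contains the diagonal.
Hence $D$ meets $1\times\Sym(P)$ in a non-trivial normal subgroup, and so contains $1\times\Alt(P)$.
This gives \ref{P2}.

By Corollary \ref{cor:Normal}, $G$ is not discrete, and a non-trivial closed normal subgroup $N$ is transitive on every port.
We now show that $N$ also moves the thin edges.

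Let $v$ be a vertex over $\Theta$ and let $a\in A$.
Let $u$ be the neighbour of $v$ along the thick edge $t_a$, and let $v'$ be the neighbour of $u$ along $p_0$.
The element $r=\langle\nu_0\rangle_u$ fixes $v$ and $v'$.
It acts as $@a$ on the thin edges at $v$, and trivially on those at $v'$.
Choose $n\in N$ fixing $u$ with $nv'=v$.
Then $rnr^{-1}n^{-1}\in N$ fixes $v$ and acts as $@a$ on the thin edges at $v$.

The states over an edge of $\Theta$ form a single component.
Thus, at every vertex $v$ of $T$, the stabiliser of $v$ in $N$ is transitive on the edges at $v$ lying over any given edge of $\Theta^+$.
It follows that the $N$-translates of one lift of the finite tree $\Theta^+$ cover $T$.
So $N$ is cocompact in $G$.
\end{proof}

\begin{lemma}\label{lemma:SecondFactor}
The group $G'$ is not discrete, and its non-trivial closed normal subgroups are cocompact.
\end{lemma}

\begin{proof}
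Let all the edges leaving a vertex of $T'$ form one port.
Ports have $|A'|\geq6$ elements, there are no thin edges, and \ref{P2} is vacuous.

For $p\in P$, the closed path $p_0^{-1}p$ in the copy of $\mathcal P$ attached at $o$, taken in the appropriate level, defines an element of $\Gamma$ fixing any chosen vertex of $T'$.
In either level, it acts on the port at that vertex by $\sigma_p$.
Hence the stabiliser of the vertex induces $\Sym(A')$, which gives \ref{P1}.

It is therefore enough to check \ref{P3} for the edges $e=\ell_2$ and $e'=\nu_1$.
The element $p_0^{-1}p_1$ fixes the port pointwise.
Beyond $\ell_2$ it acts as $p_0^{-1}t_{\ell_1}$, which is non-trivial on the next port.
Beyond $\nu_1$ it acts as $p_0^{-1}p_1$, which is trivial on the next port.
This holds in both levels because $\pi_{\ell_2}$ is an involution.

By Corollary \ref{cor:Normal}, $G'$ is not discrete, and each non-trivial closed normal subgroup is transitive on the edges at every vertex.
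Such a subgroup is cocompact.
\end{proof}

\subsection{Finite quotients}
The next lemma follows an argument of Wise \cite{Wise07}; see also \cite{BM00b,CKRW20}.

\begin{lemma}\label{lemma:NotRF}
The group $\Gamma$ is not residually finite.
\end{lemma}

\begin{proof}
Let $\Lambda$ be the fundamental group of the part of $X_{\MM^+}$ lying over $\Theta$.
This subcomplex is locally convex, so $\Lambda\leq\Gamma$.
We have $\Lambda=EW$, where $W=\pi_1(\Sigma_\MM)$ is the stabiliser of $o'$ in $\Lambda$, and $E$ is the free group of loops of letters at $o$.
The group $E$ acts simply transitively on the vertices of $T'$ in level $0$.

The loops $\nu_0\nu_1^{-1}$ and $\nu_0\ell_1^{-1}$ commute with $W$, since the new letters are neutral for $Q$.
They belong to a free basis of $E$, so their common centraliser in $\Lambda$ is exactly $W$.
If $\Lambda$ were residually finite, this centraliser would be closed in the profinite topology.
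There would then be a normal subgroup $\Lambda_1$ of finite index such that the vertices at distance $2$ from $o'$ lie in pairwise distinct $\Lambda_1$-orbits.
By normality, the same would hold around every vertex in level $0$.

An element of $\Lambda_1$ fixing such a vertex would then fix all vertices at distance $2$ from it, and by induction all of $T'$.
So the non-trivial group $W\cap\Lambda_1$ would act trivially on $T'$.
By Lemma \ref{lemma:Action}, applied to $\MM$ with its four additional neutral letters, this contradicts the faithfulness of $\MM$.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:Main} and Corollary \ref{cor:NotRE}}

\subsubsection*{Proof of Proposition \ref{prop:Enlarge}}
Only part (1) remains.
The groups $G$ and $G'$ are compactly generated, since they act cocompactly on locally finite trees, and $\Gamma$ is a cocompact lattice in $G\times G'$ with dense projections.
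By Lemmas \ref{lemma:FirstFactor} and \ref{lemma:SecondFactor} and Theorem \ref{thm:NST}, $\Gamma$ is just infinite.

We conclude as in \cite{Wil71}.
Let $\Gamma_0$ be the intersection of all subgroups of finite index of $\Gamma$.
By Lemma \ref{lemma:NotRF}, $\Gamma_0$ is non-trivial, so it has finite index.
It is therefore finitely generated and has no non-trivial finite quotient.
Let $M$ be a maximal proper normal subgroup of $\Gamma_0$, so that $\Gamma_0/M$ is infinite and simple.
The finitely many $\Gamma$-conjugates of $M$ intersect in a normal subgroup of infinite index, which must be trivial.
Hence $\Gamma_0$ is a direct product of finitely many infinite simple groups.

If there were at least two factors, then $\Gamma_0$ would contain $S\times\ZZ$ with $S$ infinite and simple.
Since $S$ is not free, the Stallings--Swan theorem shows that $S\times\ZZ$ has cohomological dimension at least $3$.
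This is impossible, as $X_{\MM^+}$ is an aspherical $2$-complex.
So $\Gamma_0$ is simple. \qed

\subsubsection*{Proof of Theorem \ref{thm:Precise}}
Take the complex $X_{\MM_h^+}$, and apply Propositions \ref{prop:Dichotomy} and \ref{prop:Enlarge}. \qed

\subsubsection*{Proof of Theorem \ref{thm:Main} and Corollary \ref{cor:NotRE}}
Choose a finitely presented group $H$ with unsolvable word problem \cite{LS77}.
If $h=1$, then every subgroup of finite index of $\Gamma_h$ has an infinite normal subgroup of infinite index.
By Theorem \ref{thm:Precise}, each of the properties of being just infinite and of being virtually simple therefore holds for $\Gamma_h$ if and only if $h\neq1$.
Neither is decidable.

Suppose that the finite complete square complexes with simple fundamental group could be enumerated.
The finite connected covers of $X_{\MM_h^+}$ can be listed, and they are complete square complexes.
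One of them has simple fundamental group if and only if $h\neq1$.
We could thus enumerate the words that are non-trivial in $H$.
Since the trivial words can also be enumerated, this would solve the word problem of $H$.
This proves Corollary \ref{cor:NotRE}, and in particular simplicity is undecidable. \qed

\section{Outlook}\label{sec:Outlook}

We have seen that the normal subgroups of $\Gamma_\MM$ can depend on a relation whose length admits no computable bound.
Our method produces commutation relations only.
It does not settle the Burnside problem for bireversible automata discussed in \cite{FM21}, which asks whether such an automaton can generate an infinite torsion group.

\subsection{Algorithmic questions}
Our complexes have several vertices, and the tree $T$ is not regular.
This is used in Lemma \ref{lemma:FirstFactor}, where different components of the automaton must lie over different edges of a tree.
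We do not know whether virtual simplicity is also undecidable for lattices acting simply transitively on the vertices of a product of two regular trees.

Finally, the lattices $\Gamma_h$ with $h\neq1$ are not residually finite, so our construction does not show that residual finiteness is undecidable for complete square complexes.

\end{document}
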